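\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.75]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
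\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\piet}{\pi_1^{\textup{\'et}}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Lotimes}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The Malcev--Grothendieck theorem for rigid spaces]{The Malcev--Grothendieck theorem for rigid analytic spaces in residue characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a connected smooth proper rigid analytic space over a complete algebraically closed field $K$ with residue field $\C$. We prove that if the \'etale fundamental group of $X$ is trivial, then every flat connection on $X$ is trivial. For algebraic $X$ this is the theorem of Malcev and Grothendieck. We assume nothing about the reduction of $X$, and the connections may have poles of any order along the special fiber. We also bound the de Rham Betti numbers of all flat connections on $X$ linearly in the rank, and we bound the number of generators of their differential Galois groups in terms of $X$ alone. The proofs realize $X$, together with a given connection, as the fiber of a holomorphic family at a generic $K$-valued point of a complex analytic germ.
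\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X$ be a connected smooth proper variety over an algebraically closed field of characteristic zero. A theorem of Malcev and Grothendieck \cite{Mal,Gro} states that
\[
\piet(X)=1 \quad\Longrightarrow\quad \text{every flat connection on $X$ is trivial.}
\]
The statement is algebraic, but the proof is transcendental. One descends $X$ and the connection to a finitely generated field, embeds this field in $\C$, and uses that the fundamental group of a compact manifold is finitely generated. The same argument, with a triangulation, bounds the de Rham Betti numbers of a connection linearly in its rank.

These statements make sense for a smooth proper rigid analytic space $X$, but the argument breaks down at its first step. Such a space is glued from convergent power series, and an abstract embedding of the coefficients in $\C$ destroys convergence. Hopf surfaces, general analytic tori and general formal deformations of K3 surfaces are all non-algebraic. Already the finiteness properties of $\piet(X)$ are delicate. In residue characteristic zero they follow from the recent work of Achinger, H\"ubner, Lara and Stix \cite{AHLS} on tame fundamental groups, and over $\C_p$ they are recorded there as an open problem.

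The present text concerns the corresponding problem for connections. Here one cannot reduce to the special fiber, even in residue characteristic zero. A connection $\nabla$ need not preserve any lattice on any formal model. In general only a multiple $a\nabla$ does, with $|a|<1$, and its reduction is a Higgs field. Coherent cohomology does not control the problem either. On the Hopf surface $(\mathbb A^2\smallsetminus 0)/q^{\mathbb Z}$, the homogeneous polynomials of degree $n$ are sections of a line bundle with flat connection. Thus the first page of the Hodge-to-de Rham spectral sequence is unbounded already in rank one.

\subsection{Main results}
Let $K$ be a complete algebraically closed non-archimedean field with residue field $\C$, for instance the completed algebraic closure of $\C(\!(t)\!)$. We write $\Conn(X)$ for the category of vector bundles with flat $K$-linear connection on a smooth rigid space $X$.

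\begin{thm}\label{intro:MG}
Let $g\colon Z\to X$ be a morphism of connected smooth proper rigid spaces over $K$.
\begin{enumerate}
\item If $\piet(X)=1$, then every object of $\Conn(X)$ is isomorphic to $(\cO_X,d)^{\oplus r}$ for some $r$.
\item If $\piet(Z)\to\piet(X)$ is surjective, then $g^*\colon\Conn(X)\to\Conn(Z)$ is fully faithful.
\item If $\piet(Z)\to\piet(X)$ is bijective, then moreover $H^1_\dR(X,E)\to H^1_\dR(Z,g^*E)$ is bijective for every $E\in\Conn(X)$.
\end{enumerate}
\end{thm}

Our second result shows that $\Conn(X)$ has the finiteness properties of the category of local systems on a finite complex.

\begin{thm}\label{intro:finite}
Let $X$ be a connected smooth proper rigid space over $K$. There is a constant $c$, depending only on $X$, such that the following hold for every $E\in\Conn(X)$.
\begin{enumerate}
\item We have $\sum_i\dim_K H^i_\dR(X,E)\le c\cdot\rk E$.
\item The differential Galois group of $E$ has a Zariski dense subgroup generated by at most $c$ elements.
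\end{enumerate}
\end{thm}

Both theorems come from a construction which replaces the embedding of the ground field in $\C$. Its outcome can be stated as follows.

\begin{thm}\label{intro:transfer}
Let $X$ be a connected smooth proper rigid space over $K$, of dimension $d$. There is a connected compact differentiable manifold $M$ of dimension $2d$ with the following properties.
\begin{enumerate}
\item The group $\piet(X)$ is isomorphic to the profinite completion of $\pi_1(M)$.
\item For every $E\in\Conn(X)$ there is a complex local system $L$ on $M$, of the same rank, such that
\[
\dim_K H^i_\dR(X,E)=\dim_\C H^i(M,L)\quad\text{for all } i.
\]
\end{enumerate}
\end{thm}

Let us describe the construction. We write $X$ as the pullback of a proper holomorphic family $\cX\to(T,0)$ along an \emph{injective} local homomorphism $\cO_{T,0}\to\cO_K$. The manifold $M$ underlies the general fiber of this family. A connection on $X$ is usually not defined over $T$, but it is defined over another such germ $T'$ mapping to $T$. There it becomes an $a$-connection for some non-zero function $a$, and so it is a genuine connection on the fibers where $a\neq0$. By injectivity, the image of $T'$ lies in no proper analytic subgerm of $T$. The general fiber therefore does not change, and one manifold serves for all connections.

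\subsection{Relation with other works and further questions}
The idea of obtaining a proper rigid space from a versal deformation of its special fiber is due to Conrad and Gabber, see \cite[\S 13]{BMS}. Their base is formal. We use instead the convergent versal deformation of Douady and Grauert, which was also used by Ruddat and Siebert \cite{RS} to approximate formal families by analytic ones. The notion of $a$-connection is that of Deligne and Simpson \cite{Sim}.

Betti realizations of non-archimedean spaces over $\C(\!(t)\!)$ have been constructed through logarithmic geometry by Berkovich \cite{Ber} and by Achinger and Talpo \cite{AT}. Theorem~\ref{intro:transfer}(1) is in the same spirit. The finite presentation of $\piet(X)$ which it implies should be compared with the main theorems of \cite{AHLS}, and we do not claim it as new. To our knowledge, the statements about arbitrary connections on non-algebraic spaces are new.

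Our method says nothing in positive residue characteristic. We do not prove Theorems~\ref{intro:MG} and~\ref{intro:finite} over $\C_p$, nor the rigid analogue of the theorem of Esnault and Mehta on stratified bundles \cite{EM}. Over $K$, we leave open whether $g^*$ is essentially surjective in Theorem~\ref{intro:MG}(3), as it is for algebraic varieties. Finally, the local system $L$ depends on choices, so Theorem~\ref{intro:transfer} is not a Riemann--Hilbert correspondence.

\subsection{Organization of the paper}
In \S 2 we set up the passage between holomorphic families and rigid spaces. The results that we quote are listed in \S 2.1. Generic points of germs and the associated fibers are studied in \S 2.2 and \S 2.3. In \S 2.4 we spread out formal schemes and vector bundles, and in \S 2.5 we compare cohomology groups.

In \S 3 we construct $M$ (\S 3.1), and we transfer connections (\S 3.2) and finite \'etale covers (\S 3.3). The group theory is in \S 3.4, and the theorems above are deduced in \S 3.5.

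\subsection{Notations and conventions}
The valuation of $K$ is non-trivial and of rank one. We denote by $\cO_K$ its valuation ring and by $\fm_K$ the maximal ideal. Since $\cO_K$ is henselian and contains $\mathbb Q$, the map $\cO_K\to\C$ has a ring-theoretic section, and we fix one. We also fix $0\neq\varpi\in\fm_K$ and put
\[
\Lambda_j\coloneqq\cO_K/\varpi^j\quad(j\ge1),\qquad \Lambda_0\coloneqq\C.
\]
An \emph{Artin algebra} is a finite-dimensional local $\C$-algebra. Every element of $\Lambda_j$ is the sum of a constant and a nilpotent element, so $\Lambda_j$ is the filtered union of its Artin subalgebras.

Complex spaces are Hausdorff and may be non-reduced. Connected spaces are non-empty. Objects over a germ $(T,0)$ are defined over some representative, which we shrink without mention. The profinite completion of a group $\Gamma$ is denoted by $\widehat\Gamma$.

\section{Complex analytic models}

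\subsection{Preliminaries}
Besides Grauert's coherence theorem, we use the following results.

\begin{enumerate}
\item[(A)] \emph{Versal deformations} \cite{Dou,Gra}. Every compact complex space $X_0$ has a proper flat deformation $\cU\to(S,0)$ with the following property. Let $R'\to R$ be a surjection of Artin algebras and $Y'$ a deformation of $X_0$ over $R'$. Then any pair consisting of a local homomorphism $\cO_{S,0}\to R$ and an isomorphism of deformations $\cU_R\simeq Y'_R$ lifts to such a pair over $R'$.

\item[(B)] \emph{Spaces of maps} \cite{Pou}. If $\cZ$ and $\cX$ are proper and flat over a complex space $T$, the functor $T'\mapsto\Hom_{T'}(\cZ_{T'},\cX_{T'})$ is represented by a complex space over $T$, namely an open subspace of the relative Douady space of $\cZ\times_T\cX$.

\item[(C)] \emph{Flattening} \cite{Hir}. Let $\cW$ be proper over a reduced germ $T$. There are a projective surjective morphism $T'\to T$ and a closed subspace $\cW'\subseteq\cW_{T'}$, flat over $T'$, which equals $\cW_{T'}$ above the complement of a nowhere dense analytic subset of $T$.

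\item[(D)] \emph{Algebraization}. A compact complex space which is a nilpotent thickening of the analytification of a proper scheme is itself the analytification of a proper scheme \cite[Theorem 7.3]{Art}. (Recall that an algebraic space which is a thickening of a scheme is a scheme.) Morphisms, coherent sheaves and coherent cohomology of proper schemes agree with their analytic counterparts \cite[XII, \S 4]{SGA1}. A closed subspace of $T\times\mathbb P^N$ is defined near the fiber over $0\in T$ by finitely many homogeneous polynomials with coefficients in $\cO_{T,0}$ \cite{GR}.

\item[(E)] \emph{Extension of covers} \cite[XII, Th\'eor\`eme 5.4]{SGA1}. A finite unramified cover of the complement of a nowhere dense analytic subset in a normal complex space $V$ extends uniquely to a finite normal branched cover of $V$.

\item[(F)] \emph{Formal models} \cite{BL,Tem}. A proper rigid space $X$ is the generic fiber of a proper flat formal $\cO_K$-scheme $\fX$, topologically of finite presentation. Given $\fX$, every coherent sheaf on $X$ comes from a finitely presented $\cO_K$-flat $\cO_\fX$-module. Every morphism $Z\to X$ of proper rigid spaces comes from a morphism $\fZ\to\fX$ for some such model $\fZ$ of $Z$.
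\end{enumerate}

\subsection{Generic points of germs}

\begin{defin}
A \emph{$K$-point} of a complex analytic germ $T=(T,0)$ is a local homomorphism of $\C$-algebras
\[
\varphi\colon A\coloneqq\cO_{T,0}\to\cO_K.
\]
We call $(T,\varphi)$ a \emph{base} if $\varphi$ is injective. A \emph{refinement} of a base $(T,\varphi)$ is a base $(T',\varphi')$ with a morphism of germs $u\colon T'\to T$ such that $\varphi'\circ u^*=\varphi$.

A property of an object over a base holds \emph{generically} if it holds above $\{f\ne0\}\subseteq T$ for some non-zero $f\in A$.
\end{defin}

\begin{rem}\label{rem:bases}
We shall use the following observations constantly.
\begin{enumerate}
\item A base is reduced and irreducible, and $K$ is flat over $A$.
\item For a refinement, $u^*$ is injective. Hence the pullback of a non-zero function is non-zero, and generic properties that are stable under base change persist under refinement.
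\item Any germ with a $K$-point yields a base, by passing to the subgerm defined by $\ker\varphi$. We call it the \emph{associated base}.
\item The maximal ideal $\fm_A$ is finitely generated, so each map $A\to\Lambda_j$ kills a power of it. Thus $\varphi$ extends continuously to $\widehat A$. It follows that $K$-points of two germs define a $K$-point of their product. In particular, any two bases have a common refinement.
\end{enumerate}
\end{rem}

\begin{lem}\label{lem:refine}
Let $(T,\varphi)$ be a base.
\begin{enumerate}
\item Given $c_1,\dots,c_n\in\cO_K$, there is a refinement $(T',\varphi')$ such that all $c_i$ lie in the image of $\varphi'$.
\item Given a projective surjective morphism $h\colon V\to T$, for instance a finite surjective one, there is a refinement $T'\to T$ which factors through $h$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), write $c_i=\bar c_i+c_i'$ with $\bar c_i\in\C$ and $c_i'\in\fm_K$. Substituting $c_i'$ for $z_i-\bar c_i$ in power series extends $\varphi$ to a $K$-point of the germ $(T\times\C^n,(0,\bar c))$ which sends $z_i$ to $c_i$. Take the associated base.

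For (2), by (D) the space $V\subseteq T\times\mathbb P^N$ is defined by homogeneous polynomials over $A$. They define a projective $A$-scheme. If its generic fiber were empty, its image would lie in the zero locus of some $f\neq0$, and so would the image of $h$. Hence the generic fiber is non-empty. As $K$ is algebraically closed, the polynomials have a common zero in $\mathbb P^N(K)$. After renumbering we can write it as $(1:c_1:\dots:c_N)$ with $c_i\in\cO_K$. The $K$-point of $T\times\C^N$ constructed in (1) kills the equations of $V$, so its associated base is a subgerm of $V$.
\end{proof}

\subsection{Families and their rigid fibers}

\begin{defin}
A \emph{family} over a germ $T$ is a proper holomorphic map $\pi\colon\cX\to T$ whose central fiber $\cX_0$ is the analytification of a proper $\C$-scheme.
\end{defin}

\begin{construction}\label{con:fiber}
Let $\cX$ be a family over $T$ and $\varphi$ a $K$-point of $T$. By (D), the infinitesimal neighborhoods of $\cX_0$ in $\cX$ are algebraic. They form a proper formal scheme over $\Spf\widehat A$. We denote its base change to $\Spf\cO_K$ by $\cX^\wedge_\varphi$, and the generic fiber of the latter by $\cX_\varphi$. The special fiber of $\cX^\wedge_\varphi$ is $\cX_0$, and $\cX^\wedge_\varphi$ is flat over $\cO_K$ if $\cX$ is flat over $T$.

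In the same way, a coherent sheaf $\cG$ on $\cX$ gives a finitely presented module $\cG^\wedge_\varphi$ on $\cX^\wedge_\varphi$ and a coherent sheaf $\cG_\varphi$ on $\cX_\varphi$. These objects do not change when we pass to the associated base or to a refinement. Their formation commutes with pullbacks, finite pushforwards, cokernels, tensor products, Fitting ideals, relative differentials and relative principal parts.
\end{construction}

\begin{rem}\label{rem:geniso}
Let $(T,\varphi)$ be a base. A coherent sheaf on $\cX$ which vanishes generically is killed by a non-zero element of $A$, by the analytic Nullstellensatz and the compactness of $\cX_0$. Consequently, if $u\colon\cG\to\cG'$ is generically an isomorphism, there are $v\colon\cG'\to\cG$ and $0\ne f\in A$ with $uv=f$ and $vu=f$. In particular $u_\varphi$ is an isomorphism.
\end{rem}

The next lemma goes in the opposite direction, from the rigid fiber to the complex fibers.

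\begin{lem}\label{lem:closed}
Let $\cX$ be a flat family over a base $(T,\varphi)$, and let $\cW\subseteq\cX$ be a closed subspace.
\begin{enumerate}
\item If $\cW_\varphi=\varnothing$, then after a refinement $\cW$ is generically empty.
\item If $\cW_\varphi=\cX_\varphi$, then after a refinement $\cW$ is generically equal to $\cX$.
\end{enumerate}
\end{lem}

\begin{proof}
By (C) and Lemma~\ref{lem:refine}(2), we may assume that there is a closed subspace $\cW'\subseteq\cW$ which is flat over $T$ and generically equal to $\cW$. Then $\cW'_\varphi=\cW_\varphi$ by Remark~\ref{rem:geniso}.

In case (1), the flat formal scheme $(\cW')^\wedge_\varphi$ has empty generic fiber, so it is empty. Thus $\cW'_0=\varnothing$, and $\cW'$ is empty by properness.

In case (2), the ideal of $(\cW')^\wedge_\varphi$ in the flat formal scheme $\cX^\wedge_\varphi$ is $\varpi$-power torsion, so it is zero. Thus $\cW'_0=\cX_0$. Since $\cW'$ is flat over $T$, its ideal $\mathcal I\subseteq\cO_\cX$ satisfies $\mathcal I/\fm_A\mathcal I=0$. By Nakayama's lemma $\cW'=\cX$ near $\cX_0$.
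\end{proof}

\begin{cor}\label{cor:locfree}
Let $\cG$ be a coherent sheaf on a flat family over a base. If $\cG_\varphi$ is locally free of rank $r$, then after a refinement $\cG$ is generically locally free of rank $r$.
\end{cor}

\begin{proof}
A coherent sheaf is locally free of rank $r$ if and only if $\Fitt_r$ is the unit ideal and $\Fitt_{r-1}$ is zero. Apply Lemma~\ref{lem:closed} to the subspaces defined by these two ideals.
\end{proof}

\begin{lem}\label{lem:dual}
Let $\cG$ be a generically locally free coherent sheaf on a flat family $\cX$ over a base.
\begin{enumerate}
\item The sheaf $\cG_\varphi$ is locally free, with dual $(\cG^\vee)_\varphi$.
\item There is $0\neq f\in A$ which kills $\Tor_i^A(\cG_x,N)$ for all $i>0$, all $x\in\cX_0$ and all $A$-modules $N$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\cG\otimes\cG^\vee\to\mathcal{E}nd(\cG)$ is generically an isomorphism. By Remark~\ref{rem:geniso}, some global section $\kappa$ of $\cG\otimes\cG^\vee$ maps to $f\cdot\id$, with $f\neq0$. The section $\kappa$ and the evaluation map satisfy the two triangle identities of a duality, up to the factor $f$. Since $\varphi(f)$ is invertible in $K$, the sheaf $\cG_\varphi$ is dualizable with dual $(\cG^\vee)_\varphi$. This proves (1).

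Writing $\kappa_x$ as a finite sum of pure tensors, we see that multiplication by $f$ on $\cG_x$ factors through a free $\cO_{\cX,x}$-module. Such a module is flat over $A$, and (2) follows.
\end{proof}

\subsection{Spreading out}
The proof of the first part below is the argument of Conrad and Gabber, with (A) in place of a formal versal deformation.

\begin{prop}\label{prop:spread}
\leavevmode
\begin{enumerate}
\item Let $\fX$ be a proper flat formal $\cO_K$-scheme, topologically of finite presentation. There is a flat family $\cX$ over a base $(T,\varphi)$ with $\cX^\wedge_\varphi\simeq\fX$.
\item Let $\cZ$ and $\cX$ be flat families over a base $(T,\varphi)$. Every morphism $\cZ^\wedge_\varphi\to\cX^\wedge_\varphi$ over $\cO_K$ is induced, after a refinement, by a morphism $\cZ\to\cX$. Two morphisms $\cZ\to\cX$ over $T$ which induce the same morphism of formal schemes are equal.
\end{enumerate}
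\end{prop}

\begin{proof}
We use that proper flat finitely presented $\Lambda_j$-schemes, their morphisms, and equalities between morphisms all descend to Artin subalgebras of $\Lambda_j$ \cite[\S\S 8, 11]{EGA}. Over an Artin algebra we identify algebraic and analytic objects by (D).

(1) Put $\fX_j=\fX\otimes\Lambda_j$. Let $\cU\to(S,0)$ be the deformation of $\fX_0$ given by (A), and let $B=\cO_{S,0}$. We construct by induction compatible pairs $(\varphi_j,\alpha_j)$, where $\varphi_j\colon B\to\Lambda_j$ has image in an Artin subalgebra and
\[
\alpha_j\colon\cU\otimes_{B,\varphi_j}\Lambda_j\simeq\fX_j
\]
is an isomorphism of deformations. For $j=0$ there is nothing to do.

Suppose that $(\varphi_j,\alpha_j)$ is given. Choose an Artin subalgebra $R'\subseteq\Lambda_{j+1}$ and a deformation $Y'$ over $R'$ which induces $\fX_{j+1}$. Let $R$ be the image of $R'$ in $\Lambda_j$. These images exhaust $\Lambda_j$ as $R'$ grows. After enlarging $R'$ we may therefore assume that $\varphi_j$ factors through $R$ and that $\alpha_j$ comes from an isomorphism $\cU_R\simeq Y'_R$. Now (A), applied to $R'\to R$, yields $(\varphi_{j+1},\alpha_{j+1})$.

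In the limit we get a $K$-point $\varphi$ of $S$ with $\cU^\wedge_\varphi\simeq\fX$. It remains to restrict $\cU$ to the associated base.

(2) Let $H\to T$ be the space of maps given by (B). The given morphism induces a morphism of special fibers, hence a point $h_0\in H$. Its reduction modulo $\varpi^j$ descends to an Artin subalgebra of $\Lambda_j$ containing the image of $A$, and so it defines a homomorphism $\cO_{H,h_0}\to\Lambda_j$. Two descents agree over a larger subalgebra, so these homomorphisms are well defined and compatible. Their limit is a $K$-point of $(H,h_0)$ which extends $\varphi$. Over the associated base, the universal morphism has the required property.

Two morphisms $\cZ\to\cX$ inducing the same formal morphism correspond to two homomorphisms $\cO_{H,h_0}\to A$ with the same composite with $\varphi$. They are equal because $\varphi$ is injective.
\end{proof}

\begin{cor}\label{cor:bundles}
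Let $\cX$ be a flat family over a base and $E$ a vector bundle of rank $r$ on $\cX_\varphi$. After a refinement there is a coherent sheaf $\cE$ on $\cX$, generically locally free of rank $r$, with $\cE_\varphi\simeq E$.
\end{cor}

\begin{proof}
Choose a model $\mathfrak E$ of $E$ on $\fX=\cX^\wedge_\varphi$ as in (F). Let $\fZ$ be the relative formal spectrum of the square-zero extension $\cO_\fX\oplus\mathfrak E$. It is proper and flat over $\cO_K$, and it comes with a finite morphism $\fZ\to\fX$ and a section of this morphism.

By Proposition~\ref{prop:spread} and Remark~\ref{rem:bases}(4), after a refinement these data come from a flat family $\cZ$ with morphisms $q\colon\cZ\to\cX$ and $\sigma\colon\cX\to\cZ$ such that $q\sigma=\id$. The morphism $q$ is proper, and it is finite on the central fiber, so it is finite. Put
\[
\cE\coloneqq\ker(\sigma^*\colon q_*\cO_\cZ\to\cO_\cX).
\]
This is a direct summand of $q_*\cO_\cZ$, so its formation commutes with base change and $\cE^\wedge_\varphi\simeq\mathfrak E$. We conclude by Corollary~\ref{cor:locfree}.
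\end{proof}

\subsection{Comparison of cohomology}
In this subsection $\pi\colon\cX\to T$ is a flat family over a base $(T,\varphi)$.

\begin{defin}
An \emph{admissible complex} on $\cX$ is a bounded complex $\cC$ whose terms are generically locally free coherent sheaves, and whose differentials are differential operators of order at most one relative to $T$.
\end{defin}

Such an operator is the same as a linear map out of a sheaf of relative principal parts. Hence $\cC$ induces complexes $\cC^\wedge_\varphi$ and $\cC_\varphi$ by Construction~\ref{con:fiber}. It also induces a complex $\cC_t$ on each fiber $\cX_t$.

\begin{prop}\label{prop:compare}
Let $\cC$ be an admissible complex. The sheaves $\mathrm R^i\pi_*\cC$ are coherent, and there are natural isomorphisms
\[
(\mathrm R^i\pi_*\cC)_0\otimes_AK\simeq H^i(\cX_\varphi,\cC_\varphi).
\]
Moreover, generically in $t\in T$,
\[
\dim_KH^i(\cX_\varphi,\cC_\varphi)=\dim_\C H^i(\cX_t,\cC_t)\quad\text{for all } i.
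\]
\end{prop}

\begin{proof}
The differentials are $\cO_T$-linear, so coherence follows from Grauert's theorem by filtering $\cC$ by its terms.

We restrict $\cC$, as a complex of sheaves of $A$-modules, to the topological space $\cX_0$. This space is compact and of finite cohomological dimension, say $e$. The complex
\[
P\coloneqq\RG(\cX_0,\cC)\simeq(\mathrm R\pi_*\cC)_0
\]
has bounded and finitely generated cohomology. The projection formula gives compatible maps
\begin{equation}\label{eq:proj}
P\Lotimes_A\Lambda_j\simeq\RG(\cX_0,\cC\Lotimes_A\Lambda_j)\longrightarrow\RG(\cX_0,\cC\otimes_A\Lambda_j),
\end{equation}
where the last tensor product is taken term by term.

Let $m$ be the number of terms of $\cC$, and choose $f\neq0$ as in Lemma~\ref{lem:dual}(2) for all of them. The cohomology sheaves of the cone of $\cC\Lotimes_A\Lambda_j\to\cC\otimes_A\Lambda_j$ are killed by $f^m$. Hence the cohomology groups of the cone of \eqref{eq:proj} are killed by $f^{m(e+1)}$, for every $j$. After taking the derived limit over $j$, they are killed by $f^{2m(e+1)}$. Since $\varphi(f)\neq0$, the derived limit of \eqref{eq:proj} becomes a quasi-isomorphism once $\varpi$ is inverted.

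We now identify the two limits. The complex $P$ is represented by a bounded above complex of finite free $A$-modules. So the limit of the left-hand sides is $P\Lotimes_A\cO_K$.

For the right-hand sides, write $\Lambda_j$ as the filtered union of its $A$-submodules $N$ of finite length. Each $\cC\otimes_AN$ is a complex of coherent sheaves and differential operators on an infinitesimal neighborhood of $\cX_0$. By (D) it is algebraic, and its analytic and algebraic hypercohomology agree, as one sees by filtering by the terms. On both sides cohomology commutes with filtered colimits. Therefore
\[
\RG(\cX_0,\cC\otimes_A\Lambda_j)\simeq\RG(\cX^\wedge_\varphi,\cC^\wedge_\varphi/\varpi^j).
\]
We compute the latter by the \v Cech complex of a finite affine cover. The derived limit over $j$ is then the \v Cech complex of $\cC^\wedge_\varphi$. After inverting $\varpi$ it computes $\RG(\cX_\varphi,\cC_\varphi)$, by Tate's acyclicity theorem. We obtain
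\[
P\Lotimes_AK\simeq\RG(\cX_\varphi,\cC_\varphi),
\]
and the stated isomorphisms follow because $K$ is flat over $A$.

In particular, $\dim_KH^i(\cX_\varphi,\cC_\varphi)$ is the generic rank of $\mathrm R^i\pi_*\cC$. Generically on $T$, the terms of $\cC$ are flat over $T$ and all the sheaves $\mathrm R^i\pi_*\cC$ are locally free. At such a point $t$ the projection formula identifies $H^i(\cX_t,\cC_t)$ with the fiber of $\mathrm R^i\pi_*\cC$. This proves the last assertion.
\end{proof}

\begin{cor}\label{cor:maps}
Let $\cG$ and $\cG'$ be generically locally free coherent sheaves on $\cX$.
\begin{enumerate}
\item For every morphism $u\colon\cG_\varphi\to\cG'_\varphi$ there are, after a refinement, an element $0\neq a\in A$ and a morphism $\tilde u\colon\cG\to\cG'$ with $\tilde u_\varphi=\varphi(a)u$.
\item If $v\colon\cG\to\cG'$ satisfies $v_\varphi=0$, then $bv=0$ for some $0\neq b\in A$.
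\end{enumerate}
\end{cor}

\begin{proof}
By Lemma~\ref{lem:dual}(1) and Proposition~\ref{prop:compare},
\[
\Hom(\cG_\varphi,\cG'_\varphi)\simeq\big(\pi_*(\cG^\vee\otimes\cG')\big)_0\otimes_AK.
\]
The map $\cG^\vee\otimes\cG'\to\mathcal{H}om(\cG,\cG')$ is generically an isomorphism. By Remark~\ref{rem:geniso}, the map $v\mapsto v_\varphi$ therefore induces an isomorphism
\[
\Hom(\cG,\cG')\otimes_AK\simeq\Hom(\cG_\varphi,\cG'_\varphi).
\]
This gives (2). For (1), write $u=\sum c_i(u_i)_\varphi$ with $c_i\in K$ and $u_i\colon\cG\to\cG'$. Choose $0\ne\lambda\in\cO_K$ with all $\lambda c_i\in\cO_K$. By Lemma~\ref{lem:refine}(1), after a refinement $\lambda=\varphi(a)$ and $\lambda c_i=\varphi(a_i)$. Take $\tilde u=\sum a_iu_i$.
\end{proof}

\section{Connections and fundamental groups}

From now on $X$ is a connected smooth proper rigid space over $K$, of dimension $d$.

\subsection{The general fiber}

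\begin{defin}
A \emph{complex model} of $X$ is a flat family $\cX$ over a base $(T,\varphi)$, with an isomorphism $\cX_\varphi\simeq X$, such that $\cX\to T$ is generically smooth with connected fibers of dimension $d$.
\end{defin}

The pullback of a complex model to a refinement is again a complex model.

\begin{prop}\label{prop:models}
The space $X$ has a complex model. Given one, say $\cX$, and a morphism $g\colon Z\to X$ from a connected smooth proper rigid space, there are after a refinement a complex model $\cZ$ of $Z$ and a morphism $\cZ\to\cX$ inducing $g$. In particular, $\cX\to T$ has a section after a refinement.
\end{prop}

\begin{proof}
By (F) and Proposition~\ref{prop:spread}(1) there is a flat family $\cX$ with $\cX_\varphi\simeq X$. By Corollary~\ref{cor:locfree} we may assume that $\Omega^1_{\cX/T}$ is generically locally free of rank $d$. A complex space whose sheaf of differentials is locally free is smooth, so the flat map $\cX\to T$ is generically smooth of relative dimension $d$. Since $H^0(X,\cO_X)=K$, Proposition~\ref{prop:compare} shows that its fibers are generically connected.

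For the second assertion, choose a formal model $\fZ\to\cX^\wedge_\varphi$ of $g$. Spread out $\fZ$ as above, pass to a common refinement, and apply Proposition~\ref{prop:spread}(2). For the last one, a point of $X(K)$ extends to a morphism $\Spf\cO_K\to\cX^\wedge_\varphi$, and we apply Proposition~\ref{prop:spread}(2) with $\cZ=T$.
\end{proof}

\begin{construction}\label{con:M}
Let $\cX\to T$ be a complex model. Choose $f\neq0$ such that $T^\circ\coloneqq\{f\neq0\}$ is smooth and the preimage $\cX^\circ\to T^\circ$ is smooth with connected fibers. Since the germ $T$ is irreducible, it has arbitrarily small representatives in which $T^\circ$ is connected and dense. We fix one. By Ehresmann's theorem $\cX^\circ\to T^\circ$ is a differentiable fiber bundle. We denote its fiber by $M$ and call it the \emph{general fiber} of the model.

For a refinement $u\colon T'\to T$ we have $u^*f\neq0$, so $u$ generically takes values in $T^\circ$. Hence the general fiber does not change under refinement, up to diffeomorphism.
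\end{construction}

\subsection{Spreading out connections}
Let $\cX\to T$ be a complex model of $X$, and write $\Omega^p=\Omega^p_{\cX/T}$.

\begin{defin}
Let $a\in A$. An \emph{$a$-connection} on a coherent sheaf $\cE$ is an $\cO_T$-linear map $D\colon\cE\to\Omega^1\otimes\cE$ such that
\[
D(he)=a\,dh\otimes e+h\,De\qquad(h\in\cO_\cX,\ e\in\cE).
\]
We extend it to $\Omega^p\otimes\cE$ by $D(\omega\otimes e)=a\,d\omega\otimes e+(-1)^p\omega\wedge De$. The map $D^2\colon\cE\to\Omega^2\otimes\cE$ is $\cO_\cX$-linear, and $D^2(\omega\otimes e)=\omega\wedge D^2e$. We call $D$ \emph{flat} if $D^2=0$.
\end{defin}

\begin{prop}\label{prop:conn}
Let $(E,\nabla)\in\Conn(X)$ have rank $r$. After a refinement there are a coherent sheaf $\cE$ on $\cX$, generically locally free of rank $r$, an element $0\neq a\in A$, and a flat $a$-connection $D$ on $\cE$, such that
\[
(\cE_\varphi,D_\varphi)\simeq(E,\varphi(a)\nabla).
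\]
\end{prop}

\begin{proof}
Choose $\cE$ by Corollary~\ref{cor:bundles}. The sheaf of relative principal parts sits in an exact sequence
\[
0\to\Omega^1\otimes\cE\to\cP^1(\cE)\xrightarrow{\ \mathrm{pr}\ }\cE\to0,
\]
so it is generically locally free. Let $\jmath\colon\cE\to\cP^1(\cE)$ be the universal operator. It satisfies $\mathrm{pr}\circ\jmath=\id$ and $\jmath(he)=h\,\jmath(e)+dh\otimes e$.

On $X$, the difference $s=\jmath-\nabla$ is a linear splitting of $\mathrm{pr}$. By Corollary~\ref{cor:maps}(1), after a refinement there are $a\neq0$ and a linear map $\tilde s\colon\cE\to\cP^1(\cE)$ with $\tilde s_\varphi=\varphi(a)s$. By Corollary~\ref{cor:maps}(2), some $b\ne0$ kills $\mathrm{pr}\circ\tilde s-a\cdot\id$. Replacing $(a,\tilde s)$ by $(ba,b\tilde s)$, we may assume that $\mathrm{pr}\circ\tilde s=a\cdot\id$. Then
\[
D\coloneqq a\jmath-\tilde s
\]
is an $a$-connection with $D_\varphi=\varphi(a)\nabla$.

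We have $(D^2)_\varphi=\varphi(a)^2\nabla^2=0$. By Corollary~\ref{cor:maps}(2) again, $b'D^2=0$ for some $b'\neq0$. The pair $(b'a,b'D)$ has all the required properties.
\end{proof}

\begin{cor}\label{cor:local}
Let $(\cE,a,D)$ have the properties stated in Proposition~\ref{prop:conn}. Generically in $t\in T$, the sheaf $L_t\coloneqq\ker(D_t\colon\cE_t\to\Omega^1_{\cX_t}\otimes\cE_t)$ is a local system of rank $r$ on $\cX_t$, and
\[
\dim_KH^i_\dR(X,E)=\dim_\C H^i(\cX_t,L_t)\quad\text{for all }i.
\]
\end{cor}

\begin{proof}
The complex $\cC=(\Omega^\bullet\otimes\cE,D)$ is admissible. Multiplication by $\varphi(a)^p$ in degree $p$ identifies the de Rham complex of $E$ with $\cC_\varphi$.

Generically, $\cX_t$ is smooth, $\cE_t$ is locally free and $a(t)\ne0$. Then $a(t)^{-1}D_t$ is a flat holomorphic connection, and $\cC_t$ is isomorphic to its de Rham complex. By the Poincar\'e lemma this complex resolves $L_t$. Now apply Proposition~\ref{prop:compare}.
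\end{proof}

\subsection{Finite \'etale covers}
Let $Q$ be a finite group. On a rigid space, as on a complex manifold, a $Q$-torsor is the same as a finite locally free commutative algebra $\cA$ of positive rank, with an action of $Q$, such that
\begin{equation}\label{eq:torsor}
\cA\otimes\cA\to\prod_{\gamma\in Q}\cA,\qquad x\otimes y\mapsto(x\cdot\gamma(y))_\gamma,
\end{equation}
is an isomorphism. If the space is smooth and proper, the number of connected components of the torsor is $\dim H^0(\cA)$.

\begin{lem}\label{lem:covers1}
Let $M$ be the general fiber of a complex model of $X$. Every finite continuous quotient $Q$ of $\piet(X)$ is a quotient of $\pi_1(M)$.
\end{lem}

\begin{proof}
Let $E$ be the algebra of a connected $Q$-torsor on $X$, and choose $\cE$ by Corollary~\ref{cor:bundles}. Apply Corollary~\ref{cor:maps}(1) to the unit, the multiplication, the actions of the elements of $Q$, and the inverse of \eqref{eq:torsor}. Dividing by the resulting functions $a$, we obtain after a refinement the corresponding maps for $\cE$, defined generically.

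The axioms of a torsor are finitely many identities between composites of these maps. After clearing denominators, Corollary~\ref{cor:maps}(2) shows that they hold generically. Thus $\cE_t$ is generically the algebra of a $Q$-torsor on $\cX_t$. This torsor is connected, since $\dim H^0(\cX_t,\cE_t)=\dim H^0(X,E)=1$ by Proposition~\ref{prop:compare}.
\end{proof}

We prove the converse in a form which keeps track of pullbacks.

\begin{lem}\label{lem:covers2}
Let $\cZ\to\cX$ be a morphism of complex models over $T$, inducing $g\colon Z\to X$, and assume that $\cX\to T$ has a section. Choose $T^\circ$ as in Construction~\ref{con:M} for both models. Let $t\in T^\circ$, and let $N\to\cX_t$ be a connected $Q$-torsor.

Then there is a connected $Q$-torsor $Y\to X$ such that $Y\times_XZ$ and $N\times_{\cX_t}\cZ_t$ have the same number of connected components.
\end{lem}

\begin{proof}
We take base points on the section. Put $\Gamma=\pi_1(\cX_t)$ and $\Pi=\pi_1(T^\circ,t)$. The section gives
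\[
\pi_1(\cX^\circ)\simeq\Gamma\rtimes\Pi.
\]
Let $\rho\colon\Gamma\to Q$ classify $N$. Since $\Gamma$ is finitely generated, the set $\Hom(\Gamma,Q)$ is finite, so the stabilizer $\Pi'\subseteq\Pi$ of $\rho$ has finite index. The homomorphism $\rho$ extends to $\Gamma\rtimes\Pi'$ by sending $\Pi'$ to $1$.

Let $V^\circ\to T^\circ$ be the connected finite cover defined by $\Pi'$. We have obtained a $Q$-torsor
\[
\cY^\circ\to\cX\times_TV^\circ
\]
whose fiber at some point above $t$ is $N$. The maps $\cY^\circ\to V^\circ$ and $\cY^\circ\times_\cX\cZ\to V^\circ$ are proper submersions onto a connected manifold. Hence all fibers of the first are connected, and all fibers of the second have as many components as $N\times_{\cX_t}\cZ_t$.

Applying (E) to the normalization of $T$, we extend $V^\circ$ to a finite surjective morphism $V\to T$. The flat map $\cX_V\to V$ is open, so the preimage of $V^\circ$ is dense in $\cX_V$. Applying (E) to the normalization of $(\cX_V)_{\mathrm{red}}$, we extend $\cY^\circ$ to a finite morphism $\cY\to\cX_V$. The action of $Q$ extends by uniqueness.

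By Lemma~\ref{lem:refine}(2) there is a refinement $(T',\varphi')$ which factors through $V$. Let $\cA$ be the pullback to $\cX_{T'}$ of the direct image of $\cO_\cY$. As $T'$ generically maps to $V^\circ$, the algebra $\cA$ is generically locally free, and \eqref{eq:torsor} is generically an isomorphism. By Lemma~\ref{lem:dual}(1) and Remark~\ref{rem:geniso}, the algebra $\cA_{\varphi'}$ is locally free on $X$ and \eqref{eq:torsor} is an isomorphism for it.

Proposition~\ref{prop:compare} gives $\dim H^0(X,\cA_{\varphi'})=1$. In particular $\cA_{\varphi'}$ has positive rank, and it defines a connected $Q$-torsor $Y\to X$. The same proposition, applied to the pullback of $\cA$ to $\cZ_{T'}$, gives the number of components of $Y\times_XZ$.
\end{proof}

\begin{cor}\label{cor:pi1}
Let $M$ be the general fiber of a complex model of $X$. Then $\piet(X)\simeq\widehat{\pi_1(M)}$.
\end{cor}

\begin{proof}
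After a refinement the model has a section. By Lemma~\ref{lem:covers1} and Lemma~\ref{lem:covers2} with $\cZ=\cX$, the two profinite groups have the same finite quotients. One of them is finitely generated, and two such groups are isomorphic \cite[\S 16.10]{FJ}.
\end{proof}

\begin{cor}\label{cor:dense}
Let $\cZ\to\cX$ and $T^\circ$ be as in Lemma~\ref{lem:covers2}. If $\piet(Z)\to\piet(X)$ is surjective (resp.\ bijective), then for every $t\in T^\circ$ the map
\[
\widehat{\pi_1(\cZ_t)}\to\widehat{\pi_1(\cX_t)}
\]
is surjective (resp.\ bijective).
\end{cor}

\begin{proof}
If the displayed map is not surjective, some connected finite Galois cover of $\cX_t$ has disconnected pullback to $\cZ_t$. By Lemma~\ref{lem:covers2}, some connected finite \'etale cover of $X$ has disconnected pullback to $Z$. Thus $\piet(Z)\to\piet(X)$ is not surjective.

In the bijective case, Corollary~\ref{cor:pi1} shows that the displayed map is a surjection between isomorphic finitely generated profinite groups. Such a surjection is bijective \cite[\S 16.10]{FJ}.
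\end{proof}

\subsection{Two lemmas on groups}
The first lemma is the group-theoretic content of the classical theorem. Its first part is the residual finiteness argument of Malcev, and its second part is due to Grothendieck.

\begin{lem}\label{lem:malcev}
Let $\Gamma'\to\Gamma$ be a homomorphism of finitely generated groups, and $V$ a finite-dimensional complex representation of $\Gamma$.
\begin{enumerate}
\item If $\widehat{\Gamma'}\to\widehat\Gamma$ is surjective, then $V^\Gamma=V^{\Gamma'}$.
\item If $\widehat{\Gamma'}\to\widehat\Gamma$ is bijective, then $H^1(\Gamma,V)\simeq H^1(\Gamma',V)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v\in V^{\Gamma'}$. In a basis of $V$, the representation and the vector $v$ are defined over a finitely generated subring $R\subseteq\C$. For each maximal ideal $\mathfrak n\subset R$ the field $R/\mathfrak n$ is finite, so $\Gamma'$ and $\Gamma$ have the same image modulo $\mathfrak n$. Hence $\gamma v\equiv v$ modulo $\mathfrak n$ for all $\gamma\in\Gamma$. The maximal ideals of $R$ have zero intersection, and (1) follows.

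Under the hypothesis of (2), restriction is an equivalence between the categories of finite-dimensional complex representations \cite[Th\'eor\`eme 1.2]{Gro}. The two groups in (2) classify extensions of $\C$ by $V$ in these categories.
\end{proof}

The second lemma is a version for algebraic groups of a familiar principle for finite groups, going back to Gasch\"utz: first cohomology controls the number of generators.

\begin{lem}\label{lem:generators}
Let $G$ be a linear algebraic group over $K$, and let $n\geq0$ be an integer. Assume that $G/G^0$ is generated by $n$ elements, and that $\dim H^1(G,V)\le n\dim V$ for every irreducible representation $V$. Then $G$ has a Zariski dense subgroup generated by $2n+2$ elements.
\end{lem}

\begin{proof}
Write $G=U\rtimes R$, where $U$ is the unipotent radical and $R$ is reductive \cite{Mos}.

A maximal torus $S\subseteq R^0$ has a dense cyclic subgroup: take an element whose coordinates are distinct primes. Only finitely many closed subgroups $H\subseteq R^0$ contain $S$. Indeed, $H^0$ is determined by a set of roots, and $H=H^0\cdot N_H(S)$. Choosing a second element outside the proper ones, we get two elements generating a dense subgroup of $R^0$. Since $R/R^0\simeq G/G^0$, the group $R$ has a dense subgroup generated by $n+2$ elements.

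The vector group $W=U/[U,U]$ is a representation of $R$. Write $W=\bigoplus V_i^{m_i}$, with $V_i$ irreducible and pairwise non-isomorphic. An element $\psi\in\Hom_R(W,V_i)$ defines the cocycle $(u,r)\mapsto\psi(u)$ on $G$. As $U$ acts trivially on $V_i$, this cocycle is a coboundary only if $\psi=0$. Hence
\[
m_i\le\dim H^1(G,V_i)\le n\dim V_i.
\]
So $W$ is a quotient of $(\bigoplus\End V_i)^n$. The representation $\bigoplus\End V_i$ is cyclic by the density theorem, and thus $W$ is generated by $n$ vectors. Lift them to $U$.

Let $H$ be the closure of the subgroup generated by the $2n+2$ chosen elements. It contains $R$. The image of $H\cap U$ in $W$ is a closed subgroup, hence a linear subspace, which is $R$-stable and contains the generators. It is therefore all of $W$. Since $U$ is nilpotent, $H\cap U=U$, and so $H=G$.
\end{proof}

\subsection{Proofs of the main theorems}
We can now assemble the preceding results.

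\begin{proof}[Proof of Theorem~\ref{intro:transfer}]
Fix a complex model of $X$ and let $M$ be its general fiber. Assertion (1) is Corollary~\ref{cor:pi1}. Given $E\in\Conn(X)$, Proposition~\ref{prop:conn} and Corollary~\ref{cor:local} produce a local system of the required rank and Betti numbers on a general fiber of a refinement. This fiber is diffeomorphic to $M$ by Construction~\ref{con:M}, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:MG}]
Assume that $\piet(Z)\to\piet(X)$ is surjective. By Proposition~\ref{prop:models}, choose a morphism of complex models $\tilde g\colon\cZ\to\cX$ inducing $g$, such that $\cX\to T$ has a section. Choose $T^\circ$ as in Lemma~\ref{lem:covers2}.

Let $E\in\Conn(X)$, and choose $(\cE,a,D)$ over a refinement by Proposition~\ref{prop:conn}. The pullback of $D$ is a flat $a$-connection on $\tilde g^*\cE$, and it has the properties of that proposition with respect to $g^*E$. Apply Corollary~\ref{cor:local} to both. Since the refinement generically maps to $T^\circ$, we find a point $t\in T^\circ$ and a local system $L$ on $\cX_t$ such that
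\begin{equation}\label{eq:both}
\dim H^i_\dR(X,E)=\dim H^i(\cX_t,L),\qquad
\dim H^i_\dR(Z,g^*E)=\dim H^i(\cZ_t,\tilde g_t^{-1}L)
\end{equation}
for all $i$. For $i\le1$ the groups on the right are cohomology groups of the fundamental groups.

By Corollary~\ref{cor:dense} and Lemma~\ref{lem:malcev}(1), the two numbers in \eqref{eq:both} agree for $i=0$. The map $H^0_\dR(X,E)\to H^0_\dR(Z,g^*E)$ is injective, because a horizontal section which vanishes at one point of the connected space $X$ is zero. So it is bijective. Taking $E=E_1^\vee\otimes E_2$ proves (2).

For (1), take for $Z$ a point $x\in X(K)$. Then $H^0_\dR(X,E)\to E_x$ is bijective. The horizontal map $H^0_\dR(X,E)\otimes_K\cO_X\to E$ is thus an isomorphism at $x$. Its determinant is horizontal, so it vanishes nowhere, and $E$ is trivial.

In the situation of (3), Corollary~\ref{cor:dense} and Lemma~\ref{lem:malcev}(2) show that the two numbers in \eqref{eq:both} agree for $i=1$. The group $H^1_\dR(X,E)$ classifies extensions of $(\cO_X,d)$ by $E$ in $\Conn(X)$. By (2), an extension which splits on $Z$ splits on $X$. Hence $H^1_\dR(X,E)\to H^1_\dR(Z,g^*E)$ is injective, and therefore bijective.
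\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:finite}]
Let $M$ be as in Theorem~\ref{intro:transfer}. Choose a finite triangulation of $M$, with $n_i$ simplices of dimension $i$. Computing the cohomology of local systems by simplicial cochains, we obtain
\begin{equation}\label{eq:bound}
\dim H^i_\dR(X,E)\le n_i\rk E\quad\text{for all }E\in\Conn(X).
\end{equation}
This proves (1).

For (2), fix $x\in X(K)$. The category $\Conn(X)$, with the fiber at $x$, is a neutral Tannakian category over $K$. The differential Galois group $G$ of $E$ is the linear algebraic group whose representations form the full Tannakian subcategory generated by $E$. We check the hypotheses of Lemma~\ref{lem:generators} with $n=n_1$.

Put $Q=G/G^0$. The algebra of functions on $Q$ corresponds to an algebra in $\Conn(X)$, which defines a $Q$-torsor on $X$. The horizontal sections of this algebra are the constants, and idempotents are horizontal, so the torsor is connected. Hence $Q$ is a quotient of $\piet(X)$, and therefore of $\pi_1(M)$. It is thus generated by $n_1$ elements.

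Let $V$ be a representation of $G$, and $E_V$ the corresponding connection. Since the subcategory is full, an extension of representations which splits in $\Conn(X)$ is split. So $H^1(G,V)$ injects into $H^1_\dR(X,E_V)$, and \eqref{eq:bound} gives $\dim H^1(G,V)\le n_1\dim V$.

By Lemma~\ref{lem:generators}, $G$ has a dense subgroup generated by $2n_1+2$ elements. The theorem follows with $c=\max(\sum_i n_i,\,2n_1+2)$.
\end{proof}

\begin{thebibliography}{AHLS26}

\bibitem[AHLS26]{AHLS} P.~Achinger, K.~H\"ubner, M.~Lara and J.~Stix, \emph{Tame fundamental groups of rigid spaces}, arXiv:2608.12601 (2026).

\bibitem[AT21]{AT} P.~Achinger and M.~Talpo, \emph{Betti realization of varieties defined by formal Laurent power series}, Geom. Topol. \textbf{25} (2021).

\bibitem[Art70]{Art} M.~Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. \textbf{91} (1970).

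\bibitem[Ber]{Ber} V.~Berkovich, \emph{Complex analytic vanishing cycles for formal schemes}, preprint.

\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem[BL93]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Formal and rigid geometry I. Rigid spaces}, Math. Ann. \textbf{295} (1993).

\bibitem[Dou74]{Dou} A.~Douady, \emph{Le probl\`eme des modules locaux pour les espaces $\C$-analytiques compacts}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).

\bibitem[EGA]{EGA} A.~Grothendieck and J.~Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[EM10]{EM} H.~Esnault and V.~Mehta, \emph{Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles}, Invent. Math. \textbf{181} (2010).

\bibitem[FJ08]{FJ} M.~Fried and M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

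\bibitem[Gra74]{Gra} H.~Grauert, \emph{Der Satz von Kuranishi f\"ur kompakte komplexe R\"aume}, Invent. Math. \textbf{25} (1974).

\bibitem[GR58]{GR} H.~Grauert and R.~Remmert, \emph{Bilder und Urbilder analytischer Garben}, Ann. of Math. \textbf{68} (1958).

\bibitem[Gro70]{Gro} A.~Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. \textbf{2} (1970).

\bibitem[Hir75]{Hir} H.~Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. \textbf{97} (1975).

\bibitem[Mal40]{Mal} A.~Malcev, \emph{On isomorphic matrix representations of infinite groups}, Mat. Sbornik \textbf{8} (1940).

\bibitem[Mos56]{Mos} G.~D.~Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956).

\bibitem[Pou69]{Pou} G.~Pourcin, \emph{Th\'eor\`eme de Douady au-dessus de $S$}, Ann. Scuola Norm. Sup. Pisa \textbf{23} (1969).

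\bibitem[RS20]{RS} H.~Ruddat and B.~Siebert, \emph{Period integrals from wall structures via tropical cycles, canonical coordinates in mirror symmetry and analyticity of toric degenerations}, Publ. Math. IH\'ES \textbf{132} (2020).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem[Sim97]{Sim} C.~Simpson, \emph{The Hodge filtration on nonabelian cohomology}, in Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 2, 1997.

\bibitem[Tem00]{Tem} M.~Temkin, \emph{On local properties of non-Archimedean analytic spaces}, Math. Ann. \textbf{318} (2000).

\end{thebibliography}

\end{document}
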